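\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\poly}{poly}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}}

\title{A Universal Sketch for Sparse Recovery\\ and All Symmetric Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many of the best linear sketches, including those for
$(1+\eps)$-approximate sparse recovery, follow one recipe: subsample the
coordinates at geometric rates and apply Count-Sketch to each sample. Its
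optimality has so far been proved one family of problems at a time. We
show that the recipe is universal.

Let the input be a vector in $\Z^N$ with polynomially bounded entries, at
most $N^{1/3}$ of them nonzero. Consider \emph{any} problem that is
invariant under permuting the coordinates and flipping their signs. If some
linear sketch solves it with $b$ bits, then one fixed subsampled
Count-Sketch solves it with $b^3\,\mathrm{polylog}(N)$ measurements. Only
the decoder depends on the problem. No continuity or monotonicity is
assumed, and the output may name coordinates, so the theorem covers sparse
recovery in every symmetric norm.

For estimating a sum $\sum_i g(x_i)$ we remove the cube, and give upper and
lower bounds in terms of one explicit parameter of $g$. This yields a
zero-one law for one-pass turnstile streams that holds for every even
nonnegative $g$ with $g(0)=0$, including the nearly periodic functions that
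earlier laws exclude.
\end{abstract}

\section{Introduction}

A linear sketch compresses a vector $x$ to $Ax$, for a random matrix $A$
with few rows, and answers a question about $x$ from these
\emph{measurements}. A central example is $(1+\eps)$-approximate sparse
recovery, which asks for an $\hat x$ with
\begin{equation}\label{eq:recovery}
  \|\hat x-x\|\le(1+\eps)\min_{k\text{-sparse }x'}\|x-x'\|.
\end{equation}
Price and Woodruff~\cite{PW11} determined the number of measurements
needed, up to logarithmic factors, for the $\ell_1$ and $\ell_2$ norms and
for both sparse and non-sparse output. Their lower bounds use three
different arguments. Yet all four bounds are attained, up to logarithmic
factors, in the same way: by Count-Sketch~\cite{CCF}, applied to $x$ or to
random subsamples of its coordinates.

Subsampled Count-Sketch goes back to Indyk and Woodruff~\cite{IW05}, who
used it for frequency moments. It has since proved nearly optimal for
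symmetric norms~\cite{BBCKY} and for large classes of sums
$\sum_i g(x_i)$~\cite{BO10,BCWY}. Each time, optimality came from a lower
bound built for the problem at hand. This leaves a basic question: is there
a problem of this kind for which a cleverer matrix does far better?

\begin{figure}[t]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\hline
Problems & Size of subsampled Count-Sketch & Source\\
\hline
$\ell_1$ and $\ell_2$ sparse recovery & $\Ot(b)$ & \cite{PW11}\\
Estimating a symmetric norm & $\Ot(b)\poly(1/\eps)$ & \cite{BBCKY}\\
$\sum_i g(x_i)$, $g$ not nearly periodic & $N^{o(1)}$ whenever $b=N^{o(1)}$ & \cite{BCWY}\\
\hline
Every symmetric problem & $\Ot(b^3)$ & Theorem~\ref{thm:main}\\
$\sum_i g(x_i)$, every $g$ & $\Ot(b/\eps^3)$ & Theorems~\ref{thm:sumupper}, \ref{thm:sumlower}\\
\hline
\end{tabular}
\caption{Subsampled Count-Sketch compared with the best linear sketch,
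which uses $b$ bits. The last row loses a constant factor in $\eps$. The
theorems give the exact parameter ranges.}
\label{fig:results}
\end{figure}

\paragraph{Our results}
We show that the answer is no. Call a problem \emph{symmetric} if it is
unchanged by permuting the coordinates and flipping their signs. We define
one subsampled Count-Sketch $\U_B$, with $\Ot(B)$ rows, entries in
$\{0,\pm1\}$, and $O(\log N)$ nonzero entries per column in expectation.
Theorem~\ref{thm:main} says that $\U_B$ with $B=\Ot(b^3)$ solves every
symmetric problem that any $b$-bit linear sketch solves. The competing
sketch may be dense and may use modular arithmetic. The problem may be
exact or approximate, may carry a promise, and may ask for coordinates of
$x$. In particular the theorem applies to~\eqref{eq:recovery} in every
symmetric norm, with no loss in $\eps$.

It follows that a symmetric problem has a linear sketch of polylogarithmic
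size if and only if $\U_B$ solves it with polylogarithmic $B$. Any such
problem can be solved while touching $O(\log N)$ counters per update in
expectation. Moreover, the data can be sketched before the problem is
specified.

For sums $\sum_i g(x_i)$ we can say which problems are easy. We define a
parameter $\Gamma_\eps$ of $g$ through a shortest-path metric on the
integers. Then $\U_B$ gives a $(1\pm3\eps)$-approximation with
$B=\Ot(\Gamma_\eps/\eps^2)$. In large enough dimension, every one-pass
algorithm, linear or not, needs $\Omega(\eps\Gamma_\eps)$ bits for a
$(1\pm\eps/4)$-approximation. This characterizes the functions that can be
summed in polylogarithmic space (Corollary~\ref{cor:law}).
Figure~\ref{fig:results} summarizes the results.

The general theorem has three limitations. It loses a cube, so it does not
recover the exponents of $\eps$ in~\cite{PW11}; we do not know whether
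$\Ot(b)$ is possible. Its decoder is not efficient. Finally, the universe
must be polynomially larger than the support of $x$. This can be arranged by
padding with zeros, but the competing sketch must then handle the padded
input.

\paragraph{Related work}
Nelson~\cite{N11} asked which families of problems admit a universal
sketch. The question of which sums can be approximated in small space is
due to Alon, Matias and Szegedy~\cite{AMS}. Braverman and
Ostrovsky~\cite{BO10} answered it for monotone $g$. Braverman, Chestnut,
Woodruff and Yang~\cite{BCWY} treated all $g$ outside a class they called
nearly periodic. They showed that this class contains easy functions and
left it open.

The closest work to ours is that of Wang~\cite{W25} and Pettie and
Wang~\cite{PW25}, who handle many nearly periodic functions by Fourier
analysis. Wang conjectured that his sketch, made of signed Poisson
subsamples, estimates every tractable sum. We prove this property for
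$\U_B$, which is a different but similar sketch. Lemma~\ref{lem:spectrum}
is a coarse version of his estimator.

Li, Nguyen and Woodruff~\cite{LNW} showed that turnstile algorithms for
arbitrarily long streams can be replaced by linear sketches. Our theorem
goes one step further for symmetric problems and identifies the sketch. It
plays the role that canonical testers play in property
testing~\cite{GT03,V11}.

\paragraph{Our techniques}
We simulate the competing sketch. By symmetry, we may move each nonzero
entry of $x$ to a random signed position. The sketch is then
$\sum_i x_i\xi_i$ for independent random columns $\xi_i$. From a
Count-Sketch we can form something similar, by giving each \emph{bucket} a
random column. The difference is that entries in the same bucket now share a
column, and we must show that the competing decoder cannot tell.

A $b$-bit sketch has at most $b$ bits of information about the $\xi_i$. So
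if $d_i$ is the Hellinger distance caused by resampling $\xi_i$, then
$\sum_i d_i^2=O(b)$, as in the analysis of Gap-$\ell_\infty$
in~\cite{BJKS}. Because the signs are random, the effect of $i$ and $j$
sharing a column is a \emph{fourth} difference of the distribution of the
sketch. That distribution is a convolution, so each of the four differences
can be applied to a separate factor. The effect is therefore about
$d_i^2d_j^2$, and hashing into $B$ buckets costs about $b^2/B$ in total.

This calculation assumes that all columns are equally informative. In
general a few columns are much more informative than the rest, as are the
large coefficients of a Cauchy sketch. They must go to buckets from sparse
subsamples. Which columns these are depends on the unknown $x$. We bound
the informativeness of every column, losing one more factor of $b$, in terms
of the function $\theta\mapsto\sum_i(1-\cos\theta x_i)$, which is cheap to
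estimate. The bound is a sum-of-sensitivities argument in the spirit of
coresets~\cite{LS10} and code sparsification~\cite{KPS}.

Finally, the competing decoder may name positions, which we must trace back
to coordinates of $x$. We show that it can only name entries that are large
in a seminorm on $\Z$ known to us, and that Count-Sketch finds the large
entries in \emph{every} seminorm on $\Z$. The latter fact also gives the
upper bound for sums.

\section{Preliminaries}

\paragraph{Notation}
Inputs come from
\[
  X=\{x\in\Z^N: |\supp(x)|\le n,\ \|x\|_\infty\le M\},
  \qquad N\ge n^3,\quad 1\le M\le N^{O(1)}.
\]
The \emph{items} of $x$ are the elements of $\supp(x)$. We write
$\Omega_N=\{\pm e_1,\dots,\pm e_N\}$ and call its elements \emph{labels}.
An expectation over a label is uniform unless stated otherwise. The notation
$\Ot$ hides powers of $\log N$, and $o(1)$ refers to $N\to\infty$. We fix an
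odd integer $L=\Theta(\log N)$ with a large enough implied constant. Random
bits are free and are available to the decoder.

A \emph{seminorm} on an abelian group is an even, nonnegative, subadditive
function that vanishes at $0$. A \emph{character} is a homomorphism to
$\R/2\pi\Z$. Let $\kappa(t)=1-\cos t$. Then $\sqrt\kappa$ is a seminorm.
For independent symmetric $t_j$,
\begin{equation}\label{eq:additive}
  \E\kappa\Big(\sum_j t_j\Big)=1-\prod_j\E\cos t_j\le\sum_j\E\kappa(t_j).
\end{equation}

\paragraph{Problems and schemes}
An \emph{answer} is a tuple $(o,v_1,\dots,v_q)$. Here $o$ is arbitrary,
$0\le q\le n$, and the $v_j$ are labels on distinct coordinates. A
\emph{problem} specifies which answers are correct for each $x\in X$.

\begin{definition}
A problem is \emph{symmetric} if, for every signed permutation matrix $P$,
the answer $(o,v_1,\dots,v_q)$ is correct for $x$ exactly when
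$(o,Pv_1,\dots,Pv_q)$ is correct for $Px$.
\end{definition}

Estimation problems have $q=0$. In sparse recovery, $o$ lists the
coefficients of $\hat x=\sum_j o_jv_j$. A promise is modeled by accepting
every answer on inputs that violate it.

\begin{definition}
For $b\ge1$, a \emph{$b$-bit scheme} is a distribution over pairs
$(\phi,\Dec)$. The map $\phi$ is a homomorphism from $\Z^N$ to an abelian
group $G$ that takes at most $2^b$ values on $\{-M,\dots,M\}^N$, and $\Dec$
maps $G$ to answers. The scheme has \emph{failure probability} $\delta_0$
if, for each $x\in X$, the answer $\Dec(\phi(x))$ is correct with
probability at least $1-\delta_0$.
\end{definition}

We may assume that $G$ is finite, since the image of $\phi$ is finitely
generated and its free part can be reduced modulo a large integer. Writing
entries in binary shows that
\begin{equation}\label{eq:count}
  \phi\text{ takes }2^{O(b\log N)}\text{ values on vectors with entries
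  bounded by }N^{O(1)}.
\end{equation}

\paragraph{Information}
We use three standard facts. Any distributions $P,P'$ satisfy
$\|P-P'\|_1\le2\|\sqrt P-\sqrt{P'}\|_2$. If $P_u$ is the law of $Y$ given
$U=u$, and $u,u'$ are independent copies of $U$, then
\begin{equation}\label{eq:hellinger}
  \E\|\sqrt{P_u}-\sqrt{P_{u'}}\|_2^2\le4I(U;Y),
\end{equation}
because $\|\sqrt P-\sqrt{P'}\|_2^2$ is at most the relative entropy.
Lastly, $\sum_iI(U_i;Y)\le H(Y)$ when the $U_i$ are independent.

\section{The sketch}

\paragraph{Count-Sketch}
A \emph{table} of width $B\ge2$ gives each coordinate $i$ an independent
uniform bucket $\beta(i)\in\{1,\dots,B\}$ and sign $\sigma_i$. It stores the
sums $z_\beta=\sum_{i:\beta(i)=\beta}\sigma_ix_i$. Its estimate of $x_i$ is
$\sigma_iz_{\beta(i)}$.

\paragraph{Subsampling}
Each coordinate independently draws a \emph{phase} $a_i$ and a
\emph{level} $\ell_i$. The two are independent, and each equals $t\ge1$ with
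probability $2^{-t}$. The coordinates with phase $a$ and level $\ell$ form
the \emph{cell} $(a,\ell)$, which is a subsample at rate $2^{-a-\ell}$. For
all $a,\ell\le L$, the sketch $\U_B$ stores:
\begin{itemize}
\item $L+1$ independent tables of width $B$ on the cell $(a,\ell)$,
  numbered $0,\dots,L$;
\item $L$ \emph{probes}, each a randomly signed sum over a fresh subsample
  of phase $a$ at rate $2^{-\ell}$.
\end{itemize}
This is $O(B\log^3N)$ measurements, and a coordinate takes part in $O(L)$ of
them in expectation. With probability $1-o(1)$, every coordinate lies in a
stored cell. We write $I_a$ for the set of items in phase $a$.

The usual guarantee for Count-Sketch concerns the absolute value. It
extends to all seminorms at the cost of a logarithm.

\begin{lemma}\label{lem:cs}
Let $\rho$ be a seminorm on $\Z$ and let $x\in X$. From $L$ tables of width
$B$ one can compute $x^*\in\{-M,\dots,M\}^N$ such that, with failure
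probability $1/N$,
\[
  \max_i\rho(x^*_i-x_i)^2\le O\Big(\frac{\log N}{B}\Big)\sum_j\rho(x_j)^2 .
\]
\end{lemma}
\begin{proof}
The error of one table on $x_i$ has the law of $Z-Z'$, defined as follows.
Let $J$ be a sample of the other items at rate $2/B$. Let $Z$ and $Z'$ be
the sums of the $x_j$ over two independent uniformly random subsets of $J$.

Fix $J$ and put $V=\sum_{j\in J}\rho(x_j)^2$. Toggling $j$ changes
$\rho(Z-t)$ by at most $\rho(x_j)$. Apply McDiarmid's inequality and a union
bound over the integers $|t|\le nM$. With probability $0.99$, for all such
$t$, both $\rho(Z-t)$ and $\rho(Z'-t)$ are within $O(\sqrt{V\log N})$ of
their common mean. Taking $t=Z'$ gives $\rho(Z-Z')^2=O(V\log N)$.

By Markov's inequality for $V$, each table therefore has $\rho$-error at
most $\Delta$ with probability $0.9$, where
$\Delta^2=O(\log N/B)\sum_j\rho(x_j)^2$. With failure probability $1/N$, for
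every $i$ a majority of the tables do. Let $x^*_i$ minimize the median
$\rho$-distance to the $L$ estimates. Then some estimate is within $\Delta$
of both $x_i$ and $x^*_i$.
\end{proof}

The probes estimate the function
$\psi_a(\theta)=\sum_{i\in I_a}\kappa(\theta x_i)$.

\begin{lemma}\label{lem:spectrum}
From the probes one can compute even functions $\hat\psi_a$ such that, with
probability $1-o(1)$, for all $a\le L$ and all $\theta\in\R/2\pi\Z$,
\begin{equation}\label{eq:spectrum}
  \tfrac12(1+\psi_a(\theta))\le\hat\psi_a(\theta)\le5(1+\psi_a(\theta)).
\end{equation}
\end{lemma}
\begin{proof}
A probe $Z$ of rate $p\le1/4$ has
$\E\cos\theta Z=\prod_{i\in I_a}(1-p\kappa(\theta x_i))$, which lies between
$1-p\psi_a(\theta)$ and $e^{-p\psi_a(\theta)}$. The function $\cos\theta Z$
is $nM$-Lipschitz in $\theta$. By Hoeffding's inequality and a net, the
average over the $L$ probes is within $0.1$ of this mean for all
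$a,p,\theta$ at once, with probability $1-o(1)$.

Let $p\le1/4$ be the largest rate whose average is at least $1/2$; one
exists because $\psi_a\le2n$. Then $p\psi_a(\theta)\le1$. Also, either
$p=1/4$ or $1-2p\psi_a(\theta)<0.6$. So $\hat\psi_a(\theta)=1/p$ lies
between $\max(4,\psi_a(\theta))$ and $4+5\psi_a(\theta)$.
\end{proof}

\section{Upper bound for all symmetric problems}

\begin{theorem}\label{thm:main}
Suppose a symmetric problem has a $b$-bit scheme with failure probability
$\delta_0$, and let $0<\delta<1$. Then the problem can be solved from
$\U_B(x)$ with failure probability $\delta_0+\delta+o(1)$ for every
$x\in X$, provided that $B\ge(b/\delta)^3\log^{O(1)}N$. The implied
constants and the $o(1)$ term do not depend on the problem.
\end{theorem}

For intuition, let the scheme be one measurement $\sum_ix_iC_i$ with
discretized Cauchy coefficients, and let $x$ have $n$ entries equal to $1$.
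Giving one coefficient to each bucket of a single table produces a value of
order $\sqrt{nB}$, while the correct order is $n$. The missing contribution
comes from the few items with very large coefficients. We recover it by
reserving the coefficients of order $2^\ell$ for a subsample of rate
$2^{-\ell}$. The decoder below does the same, with a notion of sensitivity
in place of the size of a coefficient.

\subsection{The decoder}

First we show that few elements of a small group can be prominent, even if
each is allowed to choose its own character.

\begin{lemma}\label{lem:importance}
Let $h_1,\dots,h_T$ be elements of an abelian group. Suppose the sums
$\sum_t\eta_th_t$ with $\eta\in\{0,\pm1\}^T$ take at most $2^H$ values,
where $H\ge1$. For any characters $\chi_1,\dots,\chi_T$, with the convention
$0/0=0$,
\[
  \sum_t\frac{\kappa(\chi_t(h_t))}{\sum_{t'}\kappa(\chi_t(h_{t'}))}
  =O(H\log2T).
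\]
\end{lemma}
\begin{proof}
Fix $0<\alpha\le1$ and let $p=\alpha/100$. Let the $\eta_t$ be independent,
symmetric, and nonzero with probability $p$. Put $Y=\sum_t\eta_th_t$.

Suppose the $t$th ratio is at least $\alpha$, and write
$\kappa_t=\kappa(\chi_t(h_t))$. By~\eqref{eq:additive},
$\E\kappa(\chi_t(Y-\eta_th_t))\le\kappa_t/100$. So
$\kappa(\chi_t(Y-\eta_th_t))<\kappa_t/4$ with probability at least $24/25$,
independently of $\eta_t$. By the triangle inequality for $\sqrt\kappa$, the
event $\kappa(\chi_t(Y))\ge\kappa_t/4$ has probability at least $24/25$
given $\eta_t\ne0$. Its overall probability is at most $1/25+p\le1/20$.
Hence $I(\eta_t;Y)=\Omega(p)$.

Since $\sum_tI(\eta_t;Y)\le H$, only $O(H/\alpha)$ ratios are at least
$\alpha$. Sum over dyadic $\alpha\ge1/(2T)$; the remaining ratios contribute
at most $1$.
\end{proof}

The decoder draws a pair $(\phi,\Dec)$ from the scheme. We regard this pair
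as fixed and assume~\eqref{eq:spectrum}. For each phase $a\le L$ define
\[
  \Psi_u(\chi)=\E_{u'}\hat\psi_a\big(\chi(\phi(u-u'))\big),\qquad
  s_a(u)=\max_\chi\frac{\Psi_u(\chi)}{\E_v\Psi_v(\chi)},\qquad
  \rho_a(z)^2=\sup_\theta\frac{\kappa(\theta z)}{\hat\psi_a(\theta)} .
\]
Here $u,u',v$ are labels and $\chi$ ranges over the characters of $G$. We
call $s_a(u)=s_a(-u)$ the \emph{sensitivity} of $u$. The function $\rho_a$
is a seminorm on $\Z$. The decoder knows both.

\begin{lemma}\label{lem:sensitivity}
We have $\E_us_a(u)\le S$ for a fixed $S=\Ot(b)$, and
$\sum_{i\in I_a}\rho_a(x_i)^2=\Ot(1)$.
\end{lemma}
\begin{proof}
Let $h_{i,u,u'}=x_i\phi(u-u')$ for $i\in I_a$ and labels $u,u'$. Let
$\chi_u$ attain the maximum in $s_a(u)$. By~\eqref{eq:spectrum},
\[
  s_a(u)\le10\left(1+2N\,
  \frac{\sum_{i,u'}\kappa(\chi_u(h_{i,u,u'}))}
       {\sum_{i,v,u'}\kappa(\chi_u(h_{i,v,u'}))}\right).
\]
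Average over the $2N$ labels $u$ and apply Lemma~\ref{lem:importance}, with
$H=O(b\log N)$ by~\eqref{eq:count}. For the second claim, apply
Lemma~\ref{lem:importance} to the elements $x_i\in\Z$, with $H=O(\log N)$,
and use $\hat\psi_a\ge\psi_a/2$.
\end{proof}

Sort the coordinates by increasing $s_a$ and lay them along $[0,1)$ as
intervals of length $1/N$. Define a distribution $Q_{a,\ell}$ on labels as
follows: pick a uniform point of $[1-2^{1-\ell},1-2^{-\ell})$, take the
coordinate there, and give it a uniform sign. Then
\begin{equation}\label{eq:classes}
  \sum_{\ell\ge1}2^{-\ell}Q_{a,\ell}\text{ is uniform},\qquad
  s_a(u)\le2^\ell S\quad\text{for }u\in\supp(Q_{a,\ell}).
\end{equation}
The inequality holds because all of $[1-2^{-\ell},1)$ has sensitivity at
least $s_a(u)$.

Let $W=\Ot(b/\delta)$, with $W\ge L$, be a parameter that we fix after
Lemma~\ref{lem:information}. Set
\[
  D=15SW=\Ot(b^2/\delta),\qquad \tau_\ell=\tfrac1{18}(2^\ell D)^{-1/2}.
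\]

Let $R$ be a set of pairs $(i,u)$, each consisting of a coordinate and a
label. The \emph{$R$-translation} of an answer $(o,v_1,\dots,v_q)$ treats
each $v_j$ as follows. If exactly one pair $(i,u)\in R$ has $v_j=\pm u$, it
replaces $v_j$ by $\pm e_i$, with the same sign. If no pair does, it
replaces $v_j$ by a blank. If several do, it fails. We call the translation
\emph{correct} if filling the blanks with distinct coordinates outside
$\supp(x)$ gives a correct answer for $x$. By symmetry, the choice of these
coordinates is irrelevant.

The decoder works as follows.
\begin{enumerate}
\item For each bucket $\beta$ in table $0$ of each cell $(a,\ell)$,
  independently draw $u_\beta\sim Q_{a,\ell}$. Give coordinate $i$ the label
  $u_i=\sigma_iu_{\beta(i)}$. Compute
  \[
    y=\sum_\beta z_\beta\,\phi(u_\beta)=\sum_ix_i\,\phi(u_i).
  \]
\item In each cell $(a,\ell)$, apply Lemma~\ref{lem:cs} to tables
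  $1,\dots,L$ with the seminorm $\rho_a$. \emph{List} the coordinates of the
  cell that have $\rho_a(x_i^*)\ge2\tau_\ell$.
\item Output the translation of $\Dec(y)$ by the set
  $\{(i,u_i):i\text{ is listed}\}$, filling the blanks with random
  coordinates.
\end{enumerate}

\subsection{How much the scheme sees}

For the analysis, split each phase into $L$ \emph{parts} by assigning its
items independently and uniformly. The parts of phase $a+1$ will serve as
noise that hides changes made to phase $a$.

Let $T_h$ denote translation by $h\in G$. For a distribution $f$ on $G$, or
on the product of $G$ with a finite set, put
$d_f(h)=\|T_h\sqrt f-\sqrt f\|_2$. This is a seminorm on $G$, and
$\|T_hf-f\|_1\le2d_f(h)$. By Parseval's identity, there is a probability
distribution $\nu_f$ on characters with
\begin{equation}\label{eq:parseval}
  d_f(h)^2=2\sum_\chi\nu_f(\chi)\,\kappa(\chi(h)).
\end{equation}

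In this subsection, give the items independent uniform labels $u_i$. Fix a
phase $a$. Let $f_t$ be the law of $\sum x_i\phi(u_i)$, summed over part $t$
of phase $a+1$. For each label $u$, define a seminorm on $\Z$ by
\[
  |z|_u^2=\sum_{t=1}^L\E_{u'}\,d_{f_t}\big(z\phi(u-u')\big)^2 .
\]
For $i\in I_a$, call the pair $(i,u)$ \emph{heavy} if $|x_i|_u>1/6$.

Having defined heavy pairs in every phase, let $F_t$ be the joint law of the
same sum and of the set of heavy pairs $(i,u_i)$ in that part. Define
$\|z\|_u$ in the same way as $|z|_u$, with $F_t$ in place of $f_t$. By data
processing, $|z|_u\le\|z\|_u$. Both seminorms depend on $a$, and both are
unchanged when $u$ is replaced by $-u$. Finally, put
\[
  w_a(u)=\sum_{i\in I_a}\|x_i\|_u^2,\qquad W_a=\E_uw_a(u).
\]

\begin{lemma}\label{lem:information}
Over the random choice of phases and parts, $\E W_a=\Ot(b)$ for every $a$.
\end{lemma}
\begin{proof}
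Fix $t$, and condition on the parts of phase $a+2$. This fixes the rule that
defines heavy pairs in phase $a+1$. For a set $J$ of the remaining items,
let $Y_J$ consist of $\sum_{i\in J}x_i\phi(u_i)$ together with the pairs
$(i,u_i)$, $i\in J$, that this rule calls heavy. Let $F_J$ be its law, and
put
\[
  e(i,J)=\E_{u,u'}\,d_{F_J}\big(x_i\phi(u-u')\big)^2 .
\]
Let $i\in J$, and erase from $Y_J$ the pair $(i,u_i)$ if it is present.
Given $u_i=u$, the result has law $T_{x_i\phi(u)}F_{J\setminus i}$. So
\eqref{eq:hellinger} gives $e(i,J\setminus i)\le4I(u_i;Y_J)$, and therefore
\[
  \sum_{i\in J}e(i,J\setminus i)\le4H(Y_J).
\]

Now let $J$ be part $t$ of phase $a+1$. Each remaining item $i$ is exactly
$2L$ times as likely to lie in $I_a$ as in $J$, and its assignment is
independent of $J\setminus i$. Hence
\begin{equation}\label{eq:exchange}
  \E\sum_{i\in I_a}e(i,J)=2L\,\E\sum_{i\in J}e(i,J\setminus i)
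  \le8L\,\E H(Y_J).
\end{equation}

First run this argument with the pairs omitted from $Y_J$. Then
$H(Y_J)=O(b\log N)$ by~\eqref{eq:count}. Summing over $t$ gives
$\E\sum_{i\in I_a}\E_u|x_i|_u^2=\Ot(b)$ for all $a$. Thus every phase has
$\Ot(b)$ heavy pairs $(i,u_i)$ in expectation. A pair takes $O(\log N)$ bits
to describe, so $\E H(Y_J)=\Ot(b)$ with the pairs included as well. Now sum
\eqref{eq:exchange} over $t$.
\end{proof}

By Markov's inequality, we can fix $W=\Ot(b/\delta)$ so that $W_a\le W$ for
all $a\le L$ with probability $1-\delta/3$. \emph{From here on we condition
on the phases, the parts and the probes.} We assume that $W_a\le W$ for all
$a\le L$, that \eqref{eq:spectrum} holds, and that no item has phase greater
than $L$. This fixes the seminorms and the distributions $Q_{a,\ell}$. The
levels and the tables remain random.

By~\eqref{eq:classes},
\begin{equation}\label{eq:average}
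  \sum_{\ell\ge1}2^{-\ell}\E_{u\sim Q_{a,\ell}}w_a(u)=W_a\le W.
\end{equation}
The decoder does not know $w_a$, but the sensitivities control it.

\begin{lemma}\label{lem:pointwise}
Let $a\le L$ and $u\in\supp(Q_{a,\ell})$. Then $w_a(u)\le2^{\ell+1}D$. If
$i\in I_a$ and $(i,u)$ is heavy, then $\rho_a(x_i)\ge3\tau_\ell$.
\end{lemma}
\begin{proof}
Let $\nu=\sum_t\nu_{F_t}$, a measure of total mass $L$. By
\eqref{eq:parseval},
\[
  \|z\|_u^2=2\sum_\chi\nu(\chi)\,\E_{u'}\kappa\big(z\chi(\phi(u-u'))\big).
\]
Put $\mu(u)=2\sum_\chi\nu(\chi)\Psi_u(\chi)$. Then
$\|z\|_u^2\le\rho_a(z)^2\mu(u)$. By~\eqref{eq:spectrum},
\[
  \tfrac12(w_a(u)+2L)\le\mu(u)\le5(w_a(u)+2L).
\]
By the definition of sensitivity and~\eqref{eq:classes},
\[
  \mu(u)\le s_a(u)\E_v\mu(v)\le2^\ell S\cdot5(W+2L)\le2^\ell D.
\]
Both claims follow.
\end{proof}

Say that a label $u$ is \emph{named} if $u$ or $-u$ occurs in $\Dec(y)$. A
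label that carries a small value is almost never named.

\begin{lemma}\label{lem:naming}
Fix a phase $a$ and an integer $z$. Suppose that
$y=z\phi(u)+y_1+\dots+y_L+y'$, where $u,y_1,\dots,y_L,y'$ are independent
and $y_t\sim f_t$. Suppose also that the law of $u$ is at most $\lambda$
times uniform. Then
\[
  \Pr[u\text{ is named and }|z|_u\le1/3]\le2Ln\lambda/N+2^{-L}.
\]
\end{lemma}
\begin{proof}
Fix $u$ with $|z|_u\le1/3$. By Markov's inequality, at least half of the
labels $u'$ have $d_{f_t}(h)\le1/2$ for all $t$, where $h=z\phi(u-u')$. Fix
such a $u'$. Write $f_t=p_t+r_t$ with $p_t=\min(f_t,T_{-h}f_t)$. Then
$T_hp_t\le f_t$, and $r_t$ has mass at most $1/2$. With products denoting
convolution,
\[
  f_1\cdots f_L=\sum_{t=1}^Lr_1\cdots r_{t-1}\,p_t\,f_{t+1}\cdots f_L
  +r_1\cdots r_L .
\]
So $T_hf_1\cdots f_L$ is at most $Lf_1\cdots f_L$ plus a measure of mass at
most $2^{-L}$. It follows that the law of $y$ given $u$ is at most $L$ times
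its law given $u'$, plus a measure of mass at most $2^{-L}$.

Average over these $u'$ to get
$\Pr[u\text{ is named}\mid u]\le2L\pi(u)+2^{-L}$. Here $\pi(v)$ is the
probability that $v$ is named when $z$ is placed at a uniform label. An
answer names at most $n$ coordinates, so $\E_v\pi(v)\le n/N$. Now average
over $u$.
\end{proof}

\subsection{Sharing labels is invisible}

For $0\le a\le L$, define \emph{hybrid $a$} as follows. Items in phases at
most $a$ get their labels from buckets, as in step~1 of the decoder. Items
in later phases get independent uniform labels. In the hybrids we let cells
exist for all $\ell\ge1$, so hybrid $L$ agrees with step~1 with probability
$1-o(1)$. In every hybrid, let $y=\sum_ix_i\phi(u_i)$ and let $R$ be the set
of heavy pairs $(i,u_i)$. We call an item \emph{heavy} if its pair is heavy,
and \emph{named} if its label is named.

\begin{lemma}\label{lem:swap}
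Condition on the levels, buckets and labels of all phases before $a$. Then
the laws of $(y,R)$ in hybrids $a-1$ and $a$ are at $\ell_1$ distance
$O(DW/B)$.
\end{lemma}
\begin{proof}
Combine pairs by the rule $(y,R)+(y',R')=(y+y',R\cup R')$, and let products
of measures denote the resulting convolution. It is commutative, and the
$\ell_1$ norm is submultiplicative. Let $C_i(u)$ be the law of the
contribution of item $i$ to $(y,R)$ when its label is uniform in $\{u,-u\}$.
In both hybrids, the contribution of phase $a+1$ has law $F_1\cdots F_L$.

For $i\in I_a$ and labels $u,u'$, write
$m_i=\|x_i\|_u^2+\|x_i\|_{u'}^2$. We claim that for $t\ne t'$,
\begin{equation}\label{eq:second}
  \big\|(C_i(u)-C_i(u'))F_tF_{t'}\big\|_1\le72\,m_i .
\end{equation}
If $(i,u)$ or $(i,u')$ is heavy, then the right side exceeds $2$ and there
is nothing to prove. Otherwise, put $h=x_i\phi(u)$ and $h'=x_i\phi(u')$.
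Convolution with $C_i(u)-C_i(u')$ is then the operator
\[
  \tfrac12(T_h+T_{-h}-T_{h'}-T_{-h'})
  =\tfrac12T_{-h}(T_{h+h'}-1)(T_{h-h'}-1).
\]
The triangle inequality through a uniform third label gives
$d_{F_t}(h\pm h')\le\|x_i\|_u+\|x_i\|_{u'}$, and likewise for $t'$. Apply
one difference to $F_t$ and the other to $F_{t'}$. This bounds the left side
of~\eqref{eq:second} by $2(\|x_i\|_u+\|x_i\|_{u'})^2\le4m_i$, proving the
claim.

By~\eqref{eq:classes}, hybrid $a-1$ is unchanged if each $i\in I_a$ draws
its own label from $Q_{a,\ell_i}$. Fix the levels and buckets of phase $a$,
but not the signs. Consider a bucket of level $\ell$ that holds the set $Z$
of items. With $u\sim Q_{a,\ell}$, its contribution has law
$\E_u\prod_{i\in Z}C_i(u)$ in hybrid $a$. In hybrid $a-1$ the law is
$\prod_{i\in Z}\E_uC_i(u)$.

Let $P_i(u)=\prod_{j\in Z,\,j>i}C_j(u)$, and let $u'$ be an independent copy
of $u$. The difference between the two laws telescopes to
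\[
  \frac12\sum_{i\in Z}\Big(\prod_{j\in Z,\,j<i}\E_uC_j(u)\Big)\,
  \E_{u,u'}\big[(C_i(u)-C_i(u'))(P_i(u)-P_i(u'))\big].
\]
In turn, $P_i(u)-P_i(u')$ telescopes to a sum, over $j\in Z$ with $j>i$, of
$C_j(u)-C_j(u')$ times a probability measure. Apply~\eqref{eq:second} to $i$
with $F_1F_2$ and to $j$ with $F_3F_4$. After convolution with
$F_1F_2F_3F_4$, the difference has norm
\[
  O(1)\sum_{i,j\in Z,\ i<j}\E_{u,u'}m_im_j .
\]

Replace the buckets one at a time, and then average over levels and buckets.
Two given items of $I_a$ share a bucket of level $\ell$ with probability
$4^{-\ell}/B$. So the total distance is at most
\[
  O(1)\sum_\ell\frac{4^{-\ell}}{B}\E_{u\sim Q_{a,\ell}}w_a(u)^2
  \le O\Big(\frac DB\Big)\sum_\ell2^{-\ell}\E_{u\sim Q_{a,\ell}}w_a(u)
  =O\Big(\frac{DW}{B}\Big),
\]
by Lemma~\ref{lem:pointwise} and~\eqref{eq:average}.
\end{proof}

This already suffices for problems whose answers name no coordinates. For
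the others, we must account for the fact that the decoder has its list in
place of $R$. Call $i\in I_a$ \emph{prominent} if
$\rho_a(x_i)\ge\tau_{\ell_i}$.

\begin{lemma}\label{lem:prominent}
In hybrid $a$, the probability that some item of $I_a$ is prominent and
named, but not heavy, is $\Ot(DW/B+n^2/N)$.
\end{lemma}
\begin{proof}
Let $z$ be the sum in the bucket of $i$, and let $u$ be the label of that
bucket. If $i$ is not heavy, then $|z|_u\le1/3$ or
$|z-\sigma_ix_i|_u>1/6$.

For the first case, condition on the levels, buckets and signs, and apply
Lemma~\ref{lem:naming} with $\lambda=2^{\ell_i}$. The probability that $i$
is named and $|z|_u\le1/3$ is at most
\[
  \Pr[\ell_i>L]+\sum_{\ell\le L}2^{-\ell}\big(2Ln2^\ell/N+2^{-L}\big)
  =\Ot(n/N).
\]
There are at most $n$ items.

For the second case, condition on $\ell_i=\ell$ and on $u$. Each other item
of $I_a$ joins the bucket independently, with probability $2^{-\ell}/B$ and
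a random sign. By \eqref{eq:parseval} and~\eqref{eq:additive},
$\E|z-\sigma_ix_i|_u^2\le2^{-\ell}w_a(u)/B$. By
Lemma~\ref{lem:sensitivity}, only $\Ot(2^\ell D)$ items of $I_a$ have
$\rho_a(x_i)\ge\tau_\ell$. So the expected number of prominent items in the
second case is at most
\[
  \sum_\ell\Ot(2^\ell D)\cdot2^{-\ell}\cdot
  \frac{36\cdot2^{-\ell}}{B}\E_{u\sim Q_{a,\ell}}w_a(u)=\Ot(DW/B),
\]
again by~\eqref{eq:average}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Say that hybrid $a$ \emph{succeeds} if
\begin{enumerate}
\item[(i)] the $R$-translation of $\Dec(y)$ is correct, and
\item[(ii)] every named prominent item in phases $1,\dots,a$ is heavy.
\end{enumerate}

In hybrid $0$, the labels lie on distinct coordinates with probability at
least $1-n^2/N$. In that case $\tilde x=\sum_ix_iu_i$ is a signed
permutation of $x$, and $y=\phi(\tilde x)$. By Lemma~\ref{lem:naming} with
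$\lambda=1$, all named items are heavy with probability $1-\Ot(n^2/N)$. If
both events occur and $\Dec(y)$ is correct for $\tilde x$, then (i) holds by
symmetry. So hybrid $0$ fails with probability at most
$\delta_{\phi,\Dec}+o(1)$. Here $\delta_{\phi,\Dec}$ is the probability that
$(\phi,\Dec)$ errs on a uniformly random signed permutation of $x$. Its mean
over the scheme is at most $\delta_0$.

Condition (i), and condition (ii) for the phases before $a$, depend only on
$(y,R)$ and on the levels and labels of those phases. By
Lemmas~\ref{lem:swap} and~\ref{lem:prominent}, passing from hybrid $a-1$ to
hybrid $a$ therefore adds $\Ot(DW/B+n^2/N)$ to the failure probability. We
have $DW=\Ot(b^3/\delta^2)$ and $n^2/N\le N^{-1/3}$. For $B$ as in the
theorem, the total over all $a\le L$ is at most $\delta/3+o(1)$.

It remains to check the list. By Lemma~\ref{lem:sensitivity} and Markov's
inequality, with probability $1-\delta/3$ every stored cell $(a,\ell)$ has
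$\sum\rho_a(x_i)^2=\Ot(2^{-\ell}/\delta)$, summed over the cell. Since
$B\ge(D/\delta)\log^{O(1)}N$, Lemma~\ref{lem:cs} then gives
$\rho_a(x^*_i-x_i)\le\tau_\ell$ in all cells, with probability $1-o(1)$. So
every listed coordinate is a prominent item. By Lemma~\ref{lem:pointwise},
every heavy item is listed.

If hybrid $L$ succeeds, then by (ii) the named listed coordinates are
exactly the named heavy items. Step~3 therefore computes the
$R$-translation, which is correct by (i). The random coordinates used for
the blanks are distinct and miss $\supp(x)$ with probability $1-O(n^2/N)$.
Our conditioning cost a further $\delta/3+o(1)$, so the total failure
probability is at most $\delta_0+\delta+o(1)$.
\end{proof}

\section{Measurement complexity to bit complexity}

Sparse recovery is usually stated with real matrices. These reduce to bit
schemes by rounding, as in~\cite[Lemma~5.2]{PW11}. A norm is
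\emph{symmetric} if it is invariant under signed permutations; we normalize
it so that $\|e_1\|=1$.

\begin{corollary}\label{cor:recovery}
Fix a symmetric norm, $0\le\eps\le1$, and $k\le k'\le n$. Suppose that $m$
real measurements achieve~\eqref{eq:recovery} with $k'$-sparse output and
failure probability $\delta_0$, for each input within $\ell_1$ distance
$N^{-2}$ of $X$. Then $\U_B$ with $B=\Ot(m^3)$ does the same on $X$, with an
additive error $3N^{-2}$ and failure probability $\delta_0+0.01+o(1)$.
\end{corollary}
\begin{proof}
We may assume that the matrix $A$ has orthonormal rows. Round its entries to
multiples of $N^{-O(1)}$, obtaining $A'$ with $\|A'x-Ax\|_2\le N^{-6}$
whenever $\|x\|_\infty\le M$. On such $x$, the map $x\mapsto A'x$ takes
$2^{O(m\log N)}$ values.

Run the recovery algorithm on $A'x+Aw$, where $w$ is Gaussian with
covariance $N^{-8}I$. This input is within total variation distance $N^{-2}$
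of $A(x+w)$. Also $\|w\|\le\|w\|_1\le N^{-2}$ with probability $1-1/N$. So
we have an $O(m\log N)$-bit scheme, with failure probability
$\delta_0+o(1)$, for \eqref{eq:recovery} with additive error $3N^{-2}$. That
problem is symmetric, so Theorem~\ref{thm:main} applies.
\end{proof}

\section{Upper and lower bounds for sums}

Let $g\colon\Z\to[0,\infty)$ be even, with $g(0)=0$, and not identically
zero on $\{-M,\dots,M\}$. Write $g(x)=\sum_ig(x_i)$. Define a seminorm on
$\Z$ by
\[
  \rho_g(z)=\inf\Big\{\sum_j\sqrt{g(c_j)}\ :\ \sum_jc_j=z,\ |c_j|\le M\Big\}.
\]
For $0<\eps\le1/2$ let
\[
  \Gamma_\eps=\Gamma_\eps(g,M)=\max\Big\{\frac{g(\alpha)}{\rho_g(\alpha-\alpha')^2}\ :\
  |\alpha|,|\alpha'|\le M,\ g(\alpha')<(1-\eps)g(\alpha)\Big\}\in[1,\infty].
\]
Thus $\Gamma_\eps$ is large when an expensive value can be changed
noticeably by a chain of cheap steps.

For example, $g(z)=|z|^p$ with $0<p\le2$ has $\Gamma_\eps\le(2/\eps)^p$. The
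nearly periodic function $g(z)=2^{-v(z)}$ of~\cite{BCWY}, where $2^{v(z)}$
is the largest power of two dividing $z\ne0$, has $\Gamma_\eps=1$. In both
cases $\rho_g=\sqrt g$ on $\{-M,\dots,M\}$.

\subsection{Upper bound}

\begin{theorem}\label{thm:sumupper}
For $x\in X$, the sketch $\U_B$ with $B=\Ot(\Gamma_\eps/\eps^2)$ gives a
$(1\pm3\eps)$-approximation of $g(x)$ with probability $2/3$.
\end{theorem}
\begin{proof}
We combine Lemma~\ref{lem:cs} with precision sampling~\cite{AKO}. Let $t_i$
be uniform in $(2^{-\ell_i},2^{1-\ell_i}]$, so that the $t_i$ are
independent and uniform in $(0,1]$. Let $C$ be a large constant.

By Markov's inequality, with probability $0.99$ each stored cell $(a,\ell)$
has $\sum g(x_i)=\Ot(2^{-\ell})g(x)$. Apply Lemma~\ref{lem:cs} in each cell
with the seminorm $\rho_g$. Since $\rho_g(x_j)^2\le g(x_j)$, we get
$\rho_g(x^*_i-x_i)^2=\Ot(t_i/B)g(x)$. By the definition of $\Gamma_\eps$ and
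the choice of $B$, every $i$ satisfies
\begin{equation}\label{eq:dichotomy}
  (1-\eps)g(x_i)\le g(x^*_i)\le\frac{g(x_i)}{1-\eps}
  \qquad\text{or}\qquad
  g(x_i),\,g(x^*_i)\le\frac{\eps^2}{8C}\,t_i\,g(x).
\end{equation}

For $\lambda$ an integer power of two, let
\[
  Y(\lambda)=\sum_i\max(g(x^*_i),\lambda)\,\mathbf 1[g(x^*_i)\ge\lambda t_i].
\]
Output $Y(\lambda)$ for the largest $\lambda$ that passes the test
$Y(\lambda)\ge C\lambda/\eps^2$, or output $0$ if none passes. This is
correct when $g(x)=0$, so assume that $g(x)>0$.

Let $\lambda_0$ be the power of two in
$(\eps^2g(x)/8C,\ \eps^2g(x)/4C]$. Define $Y_\pm$ like $Y$, with
$(1-\eps)^{\mp1}g(x_i)$ in place of $g(x^*_i)$. By~\eqref{eq:dichotomy},
$Y_-(\lambda)\le Y(\lambda)\le Y_+(\lambda)$ for all $\lambda\ge\lambda_0$.
Each $Y_\pm(\lambda)$ has mean $(1-\eps)^{\mp1}g(x)$ and variance at most
$2\lambda g(x)$.

We apply Chebyshev's inequality twice. For $\lambda\ge32\lambda_0$, the
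probability that $Y_+(\lambda)\ge C\lambda/\eps^2$ is
$O(\lambda_0/(C\lambda))$, and these probabilities sum to $O(1/C)$. For
$\lambda_0\le\lambda\le16\lambda_0$, both $Y_\pm(\lambda)$ are within
$\eps g(x)/4$ of their means with probability $1-O(1/C)$. When none of these
bounds fails, $\lambda_0$ passes the test, the chosen $\lambda$ is at most
$16\lambda_0$, and the output is $(1\pm3\eps)g(x)$.
\end{proof}

\subsection{Lower bound}

The lower bound applies to all one-pass turnstile algorithms. It generalizes
the Gap-$\ell_\infty$ bound~\cite{BJKS} by replacing unit steps with an
arbitrary chain; compare~\cite{AJP}.

\begin{theorem}\label{thm:sumlower}
Suppose a one-pass algorithm with $b$ bits of memory gives a
$(1\pm\eps/4)$-approximation of $g(x)$ with probability $2/3$, on every
stream of $2n$ updates of size $O(M^3)$ that ends at some
$x\in\{-M,\dots,M\}^n$. Then $b=\Omega(\eps\min(\Gamma_\eps,n/M^2))$.
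\end{theorem}
\begin{proof}
Let $K=\min(\Gamma_\eps,n/M^2)$. Take $\alpha,\alpha'$ attaining
$\Gamma_\eps$, and rescale so that $g(\alpha)=1$. Any chain of steps from
$\alpha$ to $\alpha'$ can be reordered so that it always steps toward
$\alpha'$. It then stays in $[-2M,2M]$ until it reaches $\alpha'$, and we
may stop there and remove loops. So there is a walk
$\alpha=p_0,\dots,p_t=\alpha'$ in $[-2M,2M]$, with $t\le4M$, whose steps
$c_j=p_j-p_{j-1}$ satisfy $|c_j|\le M$ and
$\sum_j\sqrt{g(c_j)}\le K^{-1/2}$. Put
\[
  \lambda_j=\sqrt{g(c_j)}+\frac1{t\sqrt K},\qquad
  \Lambda=\sum_j\lambda_j\in[K^{-1/2},2K^{-1/2}],\qquad
  n_j=\frac{\eps}{100\Lambda\lambda_j}.
\]
Then
\[
  \sum_jn_j\le\frac{t^2K}{100}\le n,\qquad
  \sum_jn_jg(c_j)\le\frac{\eps}{100},\qquad
  \sum_j\frac1{n_j}\le\frac{400}{\eps K}.
\]

For each coordinate $i$, independently choose a type $J_i$, a uniform bit
$\eta_i$, and a uniform offset $r_i\in\{1,\dots,2^{12}M^3\}$. The type is
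$j\ge1$ with probability $n_j/n$, and is otherwise $0$, with $c_0=0$. The
stream first adds $r_i+\eta_ic_{J_i}$ to each coordinate $i$, and then
subtracts $r$. Let $\Pi$ be the memory between these two halves.

We have $\sum_iI(\eta_i;\Pi\mid r,J,\text{coins})\le b$, so fix an $i$ whose
term is at most $b/n$. Let $P^z$ be the joint law of $\Pi$, the coins, and
the offsets and types of the other coordinates, when the first update to
coordinate $i$ equals $z$. Write
$\Delta(p,p')^2=\E_{r_i}\|\sqrt{P^{r_i+p}}-\sqrt{P^{r_i+p'}}\|_2^2$. By
\eqref{eq:hellinger}, $\sum_jn_j\Delta(0,c_j)^2=O(b)$.

Shifting $r_i$ by at most $2M$ barely changes its law, so
$\Delta(p_{j-1},p_j)^2\le\Delta(0,c_j)^2+2^{-10}M^{-2}$. By the triangle and
Cauchy--Schwarz inequalities,
\[
  \Delta(\alpha,\alpha')\le\sum_j\Delta(0,c_j)+\frac{t}{32M}
  \le O\Big(\sqrt{\frac{b}{\eps K}}\Big)+\frac18 .
\]

On the other hand, if $x_i=\alpha$ then $g(x)\ge1$. If $x_i=\alpha'$ then
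$g(x)\le1-0.9\eps$ with probability $0.95$, by Markov's inequality. So the
output is at least $1-\eps/4$ with probability at least $2/3$ in the first
case, and at most $1/3+0.05$ in the second. Hence
$\Delta(\alpha,\alpha')\ge1/4$, and $b=\Omega(\eps K)$.
\end{proof}

Call $g$ \emph{tractable} if, for all $n$, $M$ and $\eps$, some one-pass
algorithm with $\poly(\log(2nM)/\eps)$ bits of memory gives a
$(1\pm\eps)$-approximation of $g(x)$ with probability $2/3$. It must work on
all streams with $\poly(nM)$ updates of size $\poly(nM)$ that end in
$\{-M,\dots,M\}^n$.

\begin{corollary}\label{cor:law}
A function $g$ is tractable if and only if
$\Gamma_\eps(g,M)\le\poly(\log(2M)/\eps)$. The sketch $\U_B$, with
$B=\poly(\log(2nM)/\eps)$, estimates every tractable $g$.
\end{corollary}
\begin{proof}
If $\Gamma_\eps$ is bounded in this way, pad $x$ to dimension
$N=\Theta((nM)^3)$ and apply Theorem~\ref{thm:sumupper}. Conversely, suppose
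$g$ is tractable. Apply Theorem~\ref{thm:sumlower} with
$n=\lceil(2M/\eps)^c\rceil$. For a large enough constant $c$, the quantity
$\eps n/M^2$ exceeds the space bound by a large factor. The minimum in that
theorem must then be $\Gamma_\eps$, which gives the claimed bound.
\end{proof}

\end{document}
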